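\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_q}
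\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\inp}{in}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\rd}{rd}

\title{$q$-Steiner systems in polynomial dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A $q$-Steiner system $S_q(t,k,n)$ is the collection of hyperplanes of a paving $q$-matroid of rank $t+1$ on $\Fq^n$ whose hyperplanes all have dimension $k$. We prove that there is an absolute constant $C$ such that, for $n\geq (qk)^C$, such a system exists if and only if the natural divisibility conditions hold. Existence was previously known for sufficiently large $n$, by a method that does not give a polynomial bound. Our proof does not use the nibble. Its main ingredient is an exact algebraic decomposition of the $t$-dimensional matrix spaces of maximal rank support, which we obtain by coupling maximum rank distance codes. As consequences, we determine the parameters of paving $q$-perfect matroid designs in this range, and we obtain optimal subspace codes whose dimension grows as a power of $n$.
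\end{abstract}

\maketitle

\section{Introduction}

Interest in $q$-matroids comes largely from their connections with rank-metric codes \cite{JP} and with designs over finite fields \cite{BCIJS}. Alfarano, Byrne and Fulcher \cite{ABF} proved that a $q$-matroid factorises uniquely into irreducibles under the free product, and that irreducibility can be read from the cyclic flats. Families of subspaces with small pairwise intersections occur as the non-trivial cyclic flats of paving $q$-matroids, and they provide the known lower bounds on the number of $q$-matroids \cite{DK,JJP}. The extremal families of this kind are the $q$-Steiner systems. The corresponding $q$-matroids are irreducible, and they are $q$-analogues of perfect matroid designs \cite{BCIJS}.

A $q$-Steiner system $S_q(t,k,n)$ is a set of $k$-dimensional subspaces of $\Fq^n$ such that each $t$-dimensional subspace lies in exactly one of them. Counting the members through a fixed $i$-dimensional subspace gives the necessary conditions
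\begin{equation}\label{eq:div}
\qb{k-i}{t-i}\quad\text{divides}\quad\qb{n-i}{t-i}\qquad\text{for }0\leq i<t.
\end{equation}
For $t=1$ these systems are spreads. For $t\geq2$ no non-trivial example was known until Braun, Etzion, \"Osterg{\aa}rd, Vardy and Wassermann \cite{BEOVW} found an $S_2(2,3,13)$ by computer. Fazeli, Lovett and Vardy \cite{FLV} proved that non-trivial subspace designs exist for every $t$ if each $t$-dimensional subspace may be covered many times. For fixed $q$, $t$ and $k$, Blackburn and Etzion \cite{BE} obtained approximate Steiner systems as $n\to\infty$, and asked what happens when $k$ grows with $n$. Finally, Keevash, Sah and Sawhney \cite{KSS} proved that \eqref{eq:div} is sufficient once $n$ is large enough in terms of $q$ and $k$.

Both \cite{BE} and \cite{KSS} apply the R\"odl nibble to a hypergraph with edges of size $\nu=\qb{k}{t}\geq q^{t(k-t)}$. The estimate for the uncovered proportion in the proof of \cite[Theorem 1]{BE}, for example, is about $q^{-n/(\nu-1)}$. For fixed $q$, such estimates have content only when the dimension $n$ is at least exponential in $k$.

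In this paper we prove that \eqref{eq:div} is sufficient for all $q$ and all $1\leq t<k$ as soon as
$$n\geq(qk)^C,$$
where $C$ is an absolute constant (Theorem \ref{thm:main}). In particular, over every fixed finite field there are non-trivial Steiner systems whose strength $t$ is a fixed positive power of $n$. We do not compute $C$, and the theorem says nothing about small cases such as the $q$-Fano plane.

The overall strategy, an algebraic template followed by absorption, is due to Keevash \cite{K1}. From \cite{KSS} and \cite{K2} we also take local decoding, the splitting and elimination of signed blocks by trades, and the use of several random copies of a template or of a generating set. Blowing up a design along a vector space in order to lower its index goes back to Wilson \cite{W}. Three new ingredients give the polynomial bound. The first is a template that covers \emph{all} sufficiently generic subspaces exactly once, which removes the need for the nibble. The second is an algebraic replacement for the sparse random sets used to find small integral solutions. The third is an absorption procedure for several dense templates that overlap.

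Section \ref{sec:background} collects notation and standard tools. In section \ref{sec:algebra} we construct the exact decomposition, and in section \ref{sec:templates} we combine copies of it into an approximate Steiner system. In section \ref{sec:integral} we write the error as the boundary of a sparse signed family of blocks. In section \ref{sec:existence} we remove the negative blocks, prove the main theorem and derive its consequences. Section \ref{sec:open} lists some open problems.

\section{Background}\label{sec:background}

Throughout, $1\leq t<k$ are integers, $h=k-t$, $\nu=\qb{k}{t}$, and $E$ is an $n$-dimensional vector space over $\Fq$. We call a $j$-dimensional subspace a $j$-space, and we write $\mG_j(E)$, or $\mG_j$, for the set of $j$-spaces of $E$. A $k$-space is also called a \textbf{block}.

\begin{definition}
The \textbf{shadow} $\sh(P)$ of a set $P$ of blocks is the set of $t$-spaces contained in its members. We call $P$ a \textbf{packing} if no $t$-space lies in two of its members. The \textbf{boundary map} $\partial:\Z^{\mG_k}\to\Z^{\mG_t}$ sends a block to the sum of its $t$-subspaces.
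\end{definition}

We identify sets with their indicator vectors, so that a Steiner system is a set $P$ with $\partial P=\one$. We view an integer vector as a list of signed subspaces, with repetitions.

\begin{definition}
A \textbf{$q$-matroid} on $E$ is given by an integer-valued, monotone and submodular rank function on the subspaces of $E$, whose value at $A$ lies between $0$ and $\dim A$. A \textbf{flat} is a subspace that is maximal for its rank, and a \textbf{hyperplane} is a flat whose rank is one less than that of $E$. A $q$-matroid of rank $t+1$ is \textbf{paving} if every $t$-space has rank $t$. A $q$-matroid is a \textbf{$q$-perfect matroid design} if flats of equal rank have equal dimension.
\end{definition}

\begin{notation}\label{not:O}
Put $\kappa=qk$. The letter $c$ denotes an absolute constant that may change between occurrences. A quantity is \textbf{polynomial} if it is at most $\kappa^c$, and $O^*(x)$ denotes a quantity that is at most $q^{\kappa^c}x$. We assume that $n\geq\kappa^C$, where the absolute constant $C$ is large compared with all the constants $c$.
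\end{notation}

The conditions \eqref{eq:div} enter only through the following theorem of Ray-Chaudhuri and Singhi.

\begin{theorem}[\cite{RS}]\label{thm:RS}
If $n\geq k+t$ and \eqref{eq:div} holds, then $\one\in\partial\Z^{\mG_k}$.
\end{theorem}

\begin{lemma}\label{lem:decode}
There is a positive integer $\Delta=O^*(1)$ with the following property. If a $t$-space $X$ lies in a $(k+t)$-space $Z$, then $\Delta X=\partial\Psi$ for some $\Psi\in\Z^{\mG_k(Z)}$ whose entries have absolute value $O^*(1)$.
\end{lemma}
\begin{proof}
By \cite{Kantor}, the boundary map of $Z$ is invertible over $\mathbb Q$. The stabiliser of $X$ has $t+1$ orbits on each of $\mG_k(Z)$ and $\mG_t(Z)$. On invariant vectors, $\partial$ is therefore given by a non-singular integer matrix of order $t+1$, with entries at most $q^{2k^2}$. Now apply Cramer's rule.
\end{proof}

For a finite extension $K$ of $\Fq$, let $\mL_j(K)$ be the space of polynomials $\sum_{i<j}a_ix^{q^i}$ with $a_i\in K$. Counting roots shows that
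\begin{equation}\label{eq:moore}
\text{restriction }\mL_j(K)\to\Hom(X,K)\text{ is bijective for each $j$-dimensional $\Fq$-subspace $X\leq K$.}
\end{equation}
Equivalently, the Moore matrix $(x_m^{q^i})$ of a basis of $X$ is invertible. It follows that, whenever $\dim V\leq\dim W$, there is a chain $C_0\leq C_1\leq\cdots\leq\Hom(V,W)$ such that $C_j\to\Hom(X,W)$ is bijective for every $j$-space $X\leq V$. These are the Delsarte--Gabidulin maximum rank distance (MRD) codes \cite{Delsarte,Gabidulin}. The next lemma is the usual lifting of MRD codes; see \cite{SKK}.

\begin{lemma}\label{lem:lift}
Let $\pi:E_1\to E_2$ be a linear surjection with $\dim\ker\pi\geq k$, and let $P$ be a packing in $E_2$. Then $\{X\in\mG_t(E_1):\pi(X)\in\sh(P)\}$ is the shadow of a packing, each block of which is mapped onto a block of $P$. This packing can be chosen to contain any one given block $V$ with $\pi(V)\in P$.
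\end{lemma}
\begin{proof}
For each $U\in P$ choose a linear section $\sigma_U:U\to E_1$, and take the images of the maps $\sigma_U+f$ with $f\in C_t\leq\Hom(U,\ker\pi)$. For $U=\pi(V)$, use the section with image $V$.
\end{proof}

We will use the following two trades.

\begin{lemma}\label{lem:trades}
The following hold.
\begin{enumerate}
\item There are disjoint packings $\Omega^+,\Omega^-$ in $\Fq^{2k}$ with equal shadows, and a block $A\in\Omega^-$, such that every other block of $\Omega^+\cup\Omega^-$ meets $A$ in dimension at most $t$.
\item There are disjoint packings $\Theta^+,\Theta^-$ in $\Fq^{3k}$ with equal shadows, and blocks $A_1\in\Theta^-$, $A_2\in\Theta^+$ with $\dim(A_1\cap A_2)=t$, such that every other block of $\Theta^+\cup\Theta^-$ meets $A_1+A_2$ in a subspace of $A_1$ or of $A_2$ of dimension at most $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $\Omega^-$ and $\Omega^+$ consist of the graphs of $f$ and of $f+x^{q^t}$, respectively, where $f\in\mL_t(\F_{q^k})$. Any $A\in\Omega^-$ will do.

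For (2), choose $A'\in\Omega^+$ with $\dim(A\cap A')=t$, and glue two copies $Z_1,Z_2$ of $\Fq^{2k}$ along $A'$. With subscripts indicating the copy, put
$$\Theta^+=(\Omega_1^+\setminus\{A'\})\cup\Omega_2^-,\qquad\Theta^-=\Omega_1^-\cup(\Omega_2^+\setminus\{A'\}).$$
These have the same boundary. They are packings because $Z_1\cap Z_2=A'$ and no other member of $\Omega^+$ contains a $t$-subspace of $A'$. Finally, $Z_i\cap(A_1+A_2)=A_i$ for $i=1,2$.
\end{proof}

We recall the Chernoff bound in its adapted form. Suppose that random variables $\xi_1,\xi_2,\ldots\in[0,M]$ are revealed in order, and that the sum of their conditional expectations is always at most $\mu$. Then the inequality $e^x\leq1+2x$ on $[0,1]$ gives
\begin{equation}\label{eq:chernoff}
\Pr\Big(\sum\xi_i\geq3\mu\Big)\leq e^{-\mu/M}.
\end{equation}

\begin{definition}
A list of subspaces of $E$, of dimensions at least $t$, is \textbf{$\eps$-bounded} if every $(t-1)$-space lies in at most $\eps q^n$ of its members. Signs are ignored and repetitions are counted.
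\end{definition}

In an $\eps$-bounded list, an $a$-space with $a<t$ lies in at most $\eps q^{(t-a)n}$ members. Below, \emph{with high probability} means with probability at least $1-\exp(-q^{n/3})$.

\begin{lemma}\label{lem:extend}
Let $\mA$ be an $\eps$-bounded list of $t$-spaces or blocks, where $\eps\geq q^{-n/2}$. Enlarge each member independently by at most $2k$ random vectors, whose joint distribution is at most $\lambda$ times the uniform one. With high probability, the resulting list is $O^*(\lambda\eps)$-bounded.
\end{lemma}
\begin{proof}
Fix a $(t-1)$-space $Y$. There are $O^*(\eps q^{(t-a)n})$ members meeting $Y$ in dimension $a$. Each is enlarged to contain $Y$ with probability $O^*(\lambda q^{-(t-1-a)n})$. The expected number of enlarged members containing $Y$ is thus $O^*(\lambda\eps q^n)$. Apply \eqref{eq:chernoff} and a union bound over $Y$.
\end{proof}

\section{Decomposing the generic subspaces}\label{sec:algebra}

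In this section we construct the packing on which the rest of the paper is based.

\begin{definition}\label{def:generic}
Let $R$ be a finite-dimensional $\Fq$-space and let $D$ be a positive integer. A vector of $R^D$ has $D$ \textbf{coordinates}, which are elements of $R$. The \textbf{support} $\supp U\leq R$ of a subspace $U\leq R^D$ is the span of all coordinates of its vectors. We call $U$ \textbf{generic} if $\dim\supp U=D\dim U$.
\end{definition}

If we regard $U$ as a rank-metric code, then $\supp U$ is its rank support. We will show that, for a suitable polynomial $D$, the generic $t$-spaces form the shadow of a packing. The idea is to choose the blocks so that each $t$-subspace of a block can recover the whole block from certain linear combinations of its own coordinates.

\subsection{Coupling MRD codes}
In this subsection $B=\Fq^b$, where $b=kt$, and $X$ ranges over $\mG_t(B)$.

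\begin{definition}\label{def:cost}
Let $\Gamma,\Gamma'$ be $\Fq$-spaces and let $M:\mG_t(B)\to\Hom(\Gamma,\Gamma')$ be a function. A \textbf{realisation} of $M$ consists of $\Fq$-spaces $\mF,G$ and linear maps
$$\mF\to\Hom(B,G),\qquad\inp:\mF\to\Gamma,\qquad\out:\mF\to\Gamma'$$
such that the following hold for every $X$. Here $f|_X$ is the restriction of the image of $f$ in $\Hom(B,G)$.
\begin{enumerate}
\item[(R1)] The map $\mF\to\Hom(X,G)\oplus\Gamma$, $f\mapsto(f|_X,\inp f)$, is bijective.
\item[(R2)] If $f|_X=0$, then $\out f=M(X)\inp f$.
\end{enumerate}
The \textbf{cost} of $M$ is the least possible value of $\dim G$.
\end{definition}

By (R1) and (R2), for each $X$ there is a well-defined linear map, the \textbf{reading},
\begin{equation}\label{eq:reading}
\rd_X:\Hom(X,G)\to\Gamma',\qquad\rd_X(f|_X)=M(X)\inp f-\out f.
\end{equation}

\begin{lemma}\label{lem:closure}
Constant functions have cost $0$. The cost is subadditive under pointwise direct sums, sums and compositions. If every $M(X)$ is invertible, then $M^{-1}$ has the same cost as $M$.
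\end{lemma}
\begin{proof}
For a constant, take $\mF=\Gamma$ and $G=0$. For a direct sum, take the direct sum of the realisations. For $M_2M_1$, take $G_1\oplus G_2$ and $\{(f_1,f_2):\inp f_2=\out f_1\}$, with input $\inp f_1$ and output $\out f_2$. A sum is a direct sum composed with two constants. For $M^{-1}$, interchange $\inp$ and $\out$.
\end{proof}

Thus a matrix of polynomial order has polynomial cost if and only if its entries do. Its determinant then has polynomial cost as well. Indeed, the determinant of order $m$ is an entry of a product of $m^{O(1)}$ matrices of order $m^{O(1)}$, whose entries are affine linear in those of the given matrix \cite{MV}.

\begin{lemma}\label{lem:completion}
There are polynomially many functions $m_\mu:\mG_t(B)\to\Fq$ of polynomial cost with the following property. For each $k$-space $V\leq B$ there is a set $\mY(V)$ of families $y=(y_\mu)$, with $y_\mu\in B^h$, such that for every $t$-space $X\leq V$ the map
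$$y\longmapsto\sum_\mu m_\mu(X)\,y_\mu$$
is a bijection from $\mY(V)$ onto the set of $h$-tuples that, together with $X$, span $V$.
\end{lemma}
\begin{proof}
We construct in turn a matrix with kernel $X$, rank tests, a basis of $X$, and the required completions.

Identify $B$ with $K=\F_{q^b}$, and let $P_X(x)=\prod_{v\in X}(x-v)$. Take $\mF=\mL_{t+1}(K)$ and $G=K$. Let $\inp f$ be the coefficient of $x^{q^t}$, and let $\out f=f(u)$ for a fixed $u\in K$. By \eqref{eq:moore}, this realises multiplication by $P_X(u)$. Composing with constants, we see that the $b\times b$ matrix $\Pi=\Pi(X)$ of the linear map $P_X$ has polynomial cost. Its kernel is $X$.

Let $H$ be a submatrix of $\Pi$ in fixed rows and columns, padded with zeros to order $b$. Let $U$ be the $j\times b$ Moore matrix of a basis of $K$ over $\Fq$. Let $U'$ be the transposed $j\times b$ Moore matrix of a basis of $K'=\F_{q^{b^2}}$ over $K$. Applying \eqref{eq:moore} over $\Fq$ and then over $K$ gives $\rk(UHU')=\min\{j,\rk H\}$. Regard $UHU'$ as an $\Fq$-linear map of $(K')^j$. The $(q-1)$-th power of its determinant is the indicator of $\rk H\geq j$. Hence the indicators of $\rk H=j$ have polynomial cost.

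Let $B_p=\langle e_1,\dots,e_p\rangle$. For $W\leq B$ put
$$d_p(W)=\dim(W\cap B_p),\qquad J(W)=\{p:d_p(W)>d_{p-1}(W)\}.$$
Note that $p-d_p(X)$ is the rank of the first $p$ columns of $\Pi$. Let $N_1$ be the $0$--$1$ matrix that selects, in order, the $b-t$ rows of $\Pi$ not spanned by earlier rows. Let $N_2$ be the $0$--$1$ matrix that selects, in order, the $t$ positions in $J(X)$. Every entry of $N_1$ or $N_2$ is a product of two rank indicators. The matrix $\binom{N_1\Pi}{N_2}$ is invertible, since $\ker N_1\Pi=X$ and $N_2$ is injective on $X$. The last $t$ columns of its inverse form a basis $x(X)\in B^t$ of $X$, which has polynomial cost.

Now fix $V$. Choose $v_p\in(V\cap B_p)\setminus B_{p-1}$ for $p\in J(V)$, and put $v_p=0$ otherwise. If $X\leq V$, then $J(X)\subseteq J(V)$, and the vectors $v_p$ with $p\in J(V)\setminus J(X)$ form an $h$-tuple $v(V,X)$ completing $X$ to $V$. Its $i$-th member is
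$$\sum_{p,j}\one[d_{p-1}(X)=d_p(X)=j]\;\one[d_p(V)=j+i]\;v_p.$$
Every completing tuple can be written uniquely as $v(V,X)A+x(X)Z$, with $A\in\GL_h(q)$ and $Z\in\Fq^{t\times h}$. Let the $m_\mu$ be the entries of $x(X)$ and the functions $\one[d_{p-1}(X)=d_p(X)=j]$. For each pair $(A,Z)$, the expression $v(V,X)A+x(X)Z$ is a combination of the $m_\mu(X)$ whose coefficients do not depend on $X$. These families of coefficients form $\mY(V)$.
\end{proof}

\subsection{The decomposition}

\begin{theorem}\label{thm:cell}
There is a polynomial $D\geq k$ such that, for every $R$, the generic $t$-spaces of $R^D$ form the shadow of a packing in which every block has the same support as each of its $t$-subspaces.
\end{theorem}
\begin{proof}
Let $\Gamma=\bigoplus_\mu\Fq^h$ and $\Gamma'=\Fq^h$, and define $M(X)(\gamma_\mu)=\sum_\mu m_\mu(X)\gamma_\mu$. Choose a realisation $(\mF,G)$ of $M$ with $\dim G$ polynomial. We may assume that every reading is surjective. To arrange this, add the zero function, realised by $\mL_t(\F_{q^b})\oplus\Gamma$ with output given by a surjection $\mL_t(\F_{q^b})\to\Fq^h$. We tensor the realisation with $R$ and keep the same notation for its maps.

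Put $F=\F_{q^k}$ and $D=k+1+\dim G$, and write
$$R^D=(R\otimes F)\oplus R\oplus(R\otimes G).$$
Identify each $t$-dimensional $F$-subspace of $R\otimes F$ with $\Fq^b$ in some fixed way. For each $k$-space $S\leq R$ fix an $\Fq$-isomorphism $\beta_S:F\to S$.

Let $\mA$ be the set of maps $\alpha:F\to R\otimes F$ of the form $v\mapsto\sum_{i<t}b_iv^{q^i}$, where $b_0,\dots,b_{t-1}$ are independent over $F$. Let $B_\alpha$ be the $F$-span of the $b_i$. By \eqref{eq:moore}, $\alpha$ sends a basis of any $t$-space of $F$ to an $F$-basis of $B_\alpha$; in particular, $\alpha$ is injective. Conversely, a linear map on a $t$-space of $F$ that sends a basis to $F$-independent vectors extends to a unique member of $\mA$.

A \emph{datum} is a tuple $(\alpha,S,y,f)$ with $\alpha\in\mA$, $S\in\mG_k(R)$, $y\in\mY(\alpha(F))$ and $f\in R\otimes\mF$, such that
$$\inp f=(\ell y_\mu)_\mu,\qquad\out f=0.$$
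Here $\ell:B_\alpha\to S$ is a linear extension of $\beta_S\alpha^{-1}$, fixed for each pair $(\alpha,S)$. The block of the datum is
$$V=\{(\alpha v,\ \beta_Sv,\ f(\alpha v)):v\in F\}.$$

Let $X$ be a $t$-subspace of $V$. It is the graph of the maps $\varphi=\ell|_{\bar X}$ and $\psi=f|_{\bar X}$ over a $t$-space $\bar X\leq\alpha(F)$. By \eqref{eq:reading},
\begin{equation}\label{eq:decode}
\rd_{\bar X}(\psi)=\beta_S\alpha^{-1}\Big(\sum_\mu m_\mu(\bar X)y_\mu\Big).
\end{equation}
Hence $\varphi(\bar X)$ and the $h$ entries of $\rd_{\bar X}(\psi)$ span $S$, so that $S\leq\supp X$. It follows from (R1) that $f\in\supp X\otimes\mF$. Moreover, $B_\alpha$ is the $F$-span of $\bar X$, so it lies in $\supp X\otimes F$. We conclude that $\supp V=\supp X$. In particular, if one $t$-subspace of $V$ is generic, then all of them are.

It remains to show that every generic $t$-space $X$ lies in the block of exactly one datum. The first components of a basis of $X$ are independent over $F$, since a relation over $F$ would give a linear relation between their coordinates. So $X$ is the graph of maps $\varphi,\psi$ over a $t$-space $\bar X$, whose $F$-span $B$ has dimension $t$. As $X$ is generic and the reading is surjective, $\varphi(\bar X)$ and the entries of $\rd_{\bar X}(\psi)$ span a $k$-space. This must be $S$.

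Next, $\alpha$ must satisfy $\alpha\beta_S^{-1}\varphi(x)=x$ for all $x\in\bar X$. There is a unique such $\alpha\in\mA$, and $B_\alpha=B$. The tuple $\alpha\beta_S^{-1}\rd_{\bar X}(\psi)$ completes $\bar X$ to $\alpha(F)$, so by Lemma \ref{lem:completion} there is a unique $y$ satisfying \eqref{eq:decode}. By (R1), there is a unique $f$ with $f|_{\bar X}=\psi$ and $\inp f=(\ell y_\mu)_\mu$. Finally, \eqref{eq:reading} and \eqref{eq:decode} give $\out f=0$.

The blocks of those data whose $t$-subspaces are generic therefore form the required packing.
\end{proof}

\section{Templates}\label{sec:templates}

In this section we place several copies of the packing of Theorem \ref{thm:cell} in $E$, and we show that they overlap in a controlled way.

\begin{notation}
Let $D$ be as in Theorem \ref{thm:cell}, and write $n=Dr+w$ with $k\leq w<k+D$. Put $R=\Fq^r$ and $\eps_0=q^{-r/4}$. A \textbf{chart} is an isomorphism $E\to R^D\oplus\Fq^w$. In a chart, each vector has $D$ coordinates in $R$ and a \textbf{tail} in $\Fq^w$. Supports and generic subspaces are defined from the coordinates, as in Definition \ref{def:generic}. A \textbf{cell} is the set of generic $t$-spaces with a given support.

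By Theorem \ref{thm:cell} and Lemma \ref{lem:lift}, the generic $t$-spaces of $R^D\oplus\Fq^w$ form the shadow of a packing in which each block has the same support as its $t$-subspaces. We fix one such packing, and call its preimage under a chart the \textbf{template} of that chart. Every cell is the shadow of a subset of the template.
\end{notation}

Vectors $v_1,\dots,v_a$ are \textbf{generic over} a subspace $H$ if their $aD$ coordinates are independent modulo $\supp H$. We record three immediate facts.
\begin{enumerate}
\item[(G1)] Uniformly random vectors $v_1,\dots,v_a$ fail to be generic over $H$ with probability at most $q^{D(a+\dim H)-r}$. The same bound holds after conditioning on their independence modulo $H$.
\item[(G2)] If $v_1,\dots,v_a$ are generic over $H$, $W\leq H+\langle v_1,\dots,v_a\rangle$, and $W\cap H$ is generic, then $W$ is generic.
\item[(G3)] If $Z$ is generic and $U,U'\leq Z$, then $U$ is generic and $\supp U\cap\supp U'=\supp(U\cap U')$.
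\end{enumerate}

The next lemma says that any generic block can be inserted into the template by a local change. It plays the role of the absorbers in \cite{KSS}.

\begin{lemma}\label{lem:flip}
Every generic block $V$ belongs to a packing $\mD(V)$ whose shadow is a union of cells with supports contained in $\supp V$.
\end{lemma}
\begin{proof}
Let $\dim R_1=tD$, and let $V_1\leq R_1^D$ be a block of the packing in Theorem \ref{thm:cell}. Since $V$ is generic, there is a linear map $\pi:\supp V\to R_1$ that sends the coordinates of a basis of $V$ to those of a basis of $V_1$. It is surjective. Apply Lemma \ref{lem:lift} to the induced map $(\supp V)^D\oplus\Fq^w\to R_1^D$ and the block $V$. A $t$-space $X$ of the domain is mapped to a generic $t$-space if and only if $\pi(\supp X)=R_1$. This condition forces $X$ to be generic and depends only on its cell.
\end{proof}

Different $t$-spaces of a cell can be far apart in $E$, so we need a stronger notion than boundedness.

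\begin{definition}
Fix a chart. A \textbf{line} is a subset of $E^t$ of the form
$$\{(u_1+c_1\otimes\rho,\dots,u_t+c_t\otimes\rho):\rho\in R\},$$
where $u_l\in E$, the vectors $c_l\in\Fq^D$ are not all zero, and $c_l\otimes\rho\in R^D$ has tail zero. A set $\mU$ of $t$-spaces is \textbf{$\eps$-thin} in this chart if, on every line, at most $\eps q^r$ of the tuples are bases of members of $\mU$.
\end{definition}

\begin{lemma}\label{lem:thin}
If $\mU$ is $\eps$-thin in a chart, then it is $\eps$-bounded, and the union of the cells meeting $\mU$ is $O^*(\eps)$-thin in that chart.
\end{lemma}
\begin{proof}
The tuples with prescribed first $t-1$ members form a disjoint union of lines, which gives the first claim. Bases of two members of a cell differ by an invertible linear substitution of the $tD$ coordinates and a translation of the tails. There are $O^*(1)$ such transformations of $E^t$, and each sends lines to lines. This gives the second claim.
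\end{proof}

When there are several charts, we refer to the $i$-th by speaking of $i$-generic subspaces, $i$-cells and $i$-lines. We write $T_i$ for its template.

\begin{proposition}\label{prop:charts}
There are $z=5tD$ charts with the following properties.
\begin{enumerate}
\item Every $t$-space is $i$-generic for some $i$.
\item For $i\neq j$, let $\mB_{j,i}$ be the set of $j$-generic $t$-spaces that lie in a block of $T_i$ which is not $j$-generic. Then $\mB_{j,i}$ is $\eps_0$-thin in chart $j$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose the charts $\chi_1,\dots,\chi_z$ independently and uniformly. We have $n\leq2Dr$, so by (G1) the first property fails with probability at most $q^{tn-zr/2}<1/2$.

Fix $i\neq j$, the chart $\chi_j$ and a $j$-line, and let $X(\rho)$ be the span of the tuple with parameter $\rho$. After a change of basis we may assume that $c_1,\dots,c_a$ are independent, where $a\geq1$, and that the other $c_l$ vanish. Put $Y=\langle u_{a+1},\dots,u_t\rangle$ and $m=16tD$.

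We choose uniform independent $\rho_1,\dots,\rho_m\in R$ in turn, and we reveal $\chi_i$ gradually. At first it is revealed on $\langle u_1,\dots,u_t\rangle$. At step $s$ it is revealed on $X=X(\rho_s)$, and then on the block $V\in T_i$ containing $X$, if $X$ is an $i$-generic $t$-space. Let $H$ be the subspace on which $\chi_i$ is known before this step. Then $\dim H+k\leq t+mk$. Each exceptional event below has conditional probability at most $q^{D(t+mk)-r}$.

Apart from one exceptional event, $\rho_s$ is outside the $j$-support of $H$, so the vectors $x_l=u_l+c_l\otimes\rho_s$, $l\leq a$, are independent modulo $H$. Apart from a second, they are then $i$-generic over $H$, by (G1). Suppose that this holds, and that $X$ is a $t$-space which is both $i$-generic and $j$-generic. In chart $i$ we have
$$\supp V\cap\supp H=\supp X\cap\supp H=\supp Y.$$
Every subspace of $V$ of dimension $\dim Y+1\leq t$ is $i$-generic, so $V\cap H=Y$. Hence $V\cap(H+X)=X$. The space $\chi_i(V)$ is determined by $\chi_i(X)$. Therefore $V$ is obtained from $X$ by adding $h$ vectors that are uniform subject to independence modulo $H+X$. Apart from a third exceptional event, $V$ is thus $j$-generic.

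It follows that $X(\rho_s)\in\mB_{j,i}$ with conditional probability at most $q^{-r/2}$. Let $\theta$ be the proportion of $\rho\in R$ with $X(\rho)\in\mB_{j,i}$. We have shown that $\mathbb E\,\theta^m\leq q^{-rm/2}$, and so $\Pr(\theta>\eps_0)\leq q^{-rm/4}=q^{-4tDr}$. There are at most $z^2q^{3tDr}$ choices of $i$, $j$ and the line. The second property therefore also fails with probability less than $1/2$.
\end{proof}

\begin{notation}\label{not:P}
Fix charts as in Proposition \ref{prop:charts}. The \textbf{index} of a $t$-space is the least $i$ for which it is $i$-generic. Let $P_i$ be the set of blocks of $T_i$ that contain a $t$-space of index $i$. Let $\mB=\bigcup_{j<i}\mB_{j,i}$, which is $O^*(\eps_0)$-bounded.
\end{notation}

A block of $P_i$ is not $j$-generic for any $j<i$. Hence
\begin{equation}\label{eq:overlap}
\text{if $j<i$ and $X\in\sh(P_i)$ is $j$-generic, then $X\in\mB_{j,i}$.}
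\end{equation}

\begin{corollary}\label{cor:error}
The vector $\one-\partial(P_1+\dots+P_z)$ is $O^*(\eps_0)$-bounded.
\end{corollary}
\begin{proof}
A $t$-space of index $j$ is covered once by $P_j$, and is not covered by any $P_i$ with $i<j$. By \eqref{eq:overlap}, the vector is supported on $\mB$. Its entries have absolute value at most $z$.
\end{proof}

\section{Bounded integral solutions}\label{sec:integral}

In this section we show that a sparse vector in the image of $\partial$ has a sparse preimage. For this we need a sparse set $\mK$ of $t$-spaces such that every $t$-space lies in a block whose other $t$-subspaces all belong to $\mK$. Our dimension is too small for a random set to have this property, so we define $\mK$ by linear relations.

\begin{lemma}\label{lem:relations}
Let $X_0$ be a $t$-subspace of a $k$-dimensional space $V_0$. There are a polynomial $d$ and a subspace $N\leq V_0^d$ such that
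\begin{enumerate}
\item $N\cap Y^d=0$ for every $(t-1)$-space $Y\leq V_0$;
\item for a $t$-space $X\leq V_0$, we have $N\cap X^d=0$ if and only if $X=X_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $V_0=X_0\oplus U_0$ and fix bases of the summands. Let $\mU$ consist of the graphs of the maps $U_0\to X_0$ whose matrices have at most one non-zero entry. These are at most $qk^2$ complements of $X_0$. Every $t$-space $X\neq X_0$ meets one of them non-trivially. Indeed, if $X\cap U_0=0$, then $X$ is the graph of some non-zero $\psi:X_0\to U_0$. We can then choose a matrix $M$ with one non-zero entry such that $\psi M$ has rank one and trace $1$. A non-zero fixed vector of $\psi M$ gives a non-zero vector of $X$ in the graph of $M$.

Identify $V_0^k$ with $\Hom(V_0^*,\Fq^k)$, so that $X^k$ consists of the maps vanishing on $X^\perp$. Take the MRD codes $C_h\leq C_{h+1}$ in this space, and a subspace $C'$ between them with $\dim C'/C_h=h$. Then $C'\cap Y^k=0$ for every $(t-1)$-space $Y$. For every $t$-space $X$ we have $V_0^k=C_h\oplus X^k$, so $C'\cap X^k\to C'/C_h$ is bijective.

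For $U\in\mU$ choose a surjection $\mu_U:C'\to U$ with kernel $C_h$, and let $N_U\leq V_0^{k+1}$ be its graph. Then $N_U\cap Y^{k+1}=0$ and $N_U\cap X^{k+1}\cong U\cap X$. The space $N=\bigoplus_{U\in\mU}N_U$ has the required properties.
\end{proof}

We extend any map $\eta:\mG_t\to\mG_k$ linearly to $\Z^{\mG_t}$. Put $e=\dim N$.

\begin{lemma}\label{lem:nikodym}
Let $s$ be an integer with $1\leq s\leq n/(2d)$. There is a random pair $(\mK,\eta)$, with $\mK\subseteq\mG_t$ and $\eta:\mG_t\to\mG_k$, whose distribution is invariant under $\GL(E)$ and which has the following properties.
\begin{enumerate}
\item $\mK$ is $O^*(q^{-s})$-bounded, and $\partial\eta(X)-X$ is supported on $\mK$ for every $X$.
\item With high probability, the list $(\eta(X):X\in\mG_t)$ is $O^*(1)$-bounded.
\item If $\mA\subseteq\mG_t$ is a fixed $\eps$-bounded set and $\eps\geq q^{-n/2}$, then with high probability the list $(\eta(X):X\in\mA)$ is $O^*(q^{es}\eps)$-bounded.
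\end{enumerate}
\end{lemma}
\begin{proof}
Choose a uniformly random surjection $p=(p_1,\dots,p_d):E\to(\Fq^s)^d$. Let $\mK$ consist of the $t$-spaces that have a spanning tuple $(x_1,\dots,x_d)$ with $\sum_lp_l(x_l)=0$. Fix a $(t-1)$-space $Y$. There are at most $q^{td}$ ways to express such a tuple for $Y+\langle y\rangle$ in terms of $y$ and a fixed basis of $Y$. Each imposes $s$ independent affine conditions on $y$. So $\mK$ is $q^{td-s}$-bounded.

Call $\varphi\in\Hom(V_0,E)$ \emph{special} if $\sum_lp_l(\varphi u_l)=0$ for all $u\in N$. The special maps form a subspace of codimension at most $es$. As $\varphi$ varies, $u\mapsto\sum_lp_l(\varphi u_l)$ runs through all linear maps $V_0^d\to\Fq^s$. Hence, if $W\leq V_0$ and $N\cap W^d=0$, every linear map $W\to E$ has a special extension. This applies to $X_0$ and to all $(t-1)$-spaces of $V_0$.

Independently for each $X$, choose a uniform isomorphism $X_0\to X$, and then a uniform special extension $\varphi$, conditioned on being injective. The values of an unconditioned extension on a complement of $X_0$ are invariant in distribution under translation by $\ker p$, and $\dim\ker p\geq n/2$. So the conditioning event has probability at least $1/2$. Put $\eta(X)=\varphi(V_0)$. If $X'\neq X_0$ is a $t$-space of $V_0$, then $N\cap(X')^d$ contains a non-zero tuple, which spans $X'$ by Lemma \ref{lem:relations}(1). Thus $\varphi(X')\in\mK$, which proves (1).

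A uniform special map has uniform restrictions to $X_0$ and to each $(t-1)$-space of $V_0$. The probability that it is injective with image containing a given $(t-1)$-space $Y$ is therefore $O^*(q^{-(t-1)n})$. Summing over the at most $q^{tn}$ restrictions to $X_0$, we see that the expected number of $X$ with $Y\leq\eta(X)$ is $O^*(q^n)$. Now (2) follows from \eqref{eq:chernoff}, applied with $p$ fixed. Property (3) is Lemma \ref{lem:extend} with $\lambda=2q^{es}$.
\end{proof}

\begin{proposition}\label{prop:integral}
If $f\in\partial\Z^{\mG_k}$ is $O^*(\eps_0)$-bounded, then $f=\partial\Phi$ for some $q^{-n/\kappa^c}$-bounded $\Phi\in\Z^{\mG_k}$.
\end{proposition}
\begin{proof}
We use Lemma \ref{lem:nikodym} at the two scales $s_1=\lfloor r/(4d)\rfloor$ and $s=\lfloor s_1/(2e)\rfloor$. Note that $s\geq n/\kappa^c$.

Fix a pair $(\mK_1,\eta_1)$ at scale $s_1$. Let $\mA$ consist of $\mK_1$ and the $t$-spaces on which $f$ is non-zero. This set is $O^*(q^{-s_1})$-bounded. If $f=\partial\Phi_0$, then
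$$\Phi_0=\sum_V\Phi_0(V)\,(V-\eta_1\partial V)+\sum_Xf(X)\,\eta_1(X).$$
Let $\mS$ consist of the vectors $V-\eta_1\partial V$, for all blocks $V$, and $\eta_1(X)$, for $f(X)\neq0$. Then $|\mS|\leq2q^{kn}$, and $f$ is an integer combination of the $\partial\Psi$ with $\Psi\in\mS$. Each $\Psi\in\mS$ involves at most $\nu+1$ blocks, and $\partial\Psi$ is supported on $\mA$.

Consider the following experiment. Choose $(\mK,\eta)$ at scale $s$, and choose $M=\lceil q^{tn-s/2}\rceil$ uniform independent blocks $V_1,\dots,V_M$. Write $\rho(V)=\partial(V-\eta\partial V)$, which is supported on $\mK$. Call $V$ \emph{good} if $\rho(V)$ lies in the span of $\rho(V_1),\dots,\rho(V_M)$ modulo the integer $\Delta$ of Lemma \ref{lem:decode}.

A chain of subgroups of $(\Z/\Delta\Z)^{\mK}$ has length at most $|\mK|\log_2\Delta=O^*(q^{tn-s})$. The probability that $\rho(V_m)$ enlarges the span of its predecessors is non-increasing in $m$. So a further uniform block fails to be good with probability $O^*(q^{tn-s})/M\leq1/(2\nu+2)$. By invariance under $\GL(E)$, the same bound holds for each fixed block. Hence, for each $\Psi\in\mS$, all blocks of $\Psi$ are good with probability at least $1/2$.

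Let $\mathcal H$ be the set of blocks occurring in the vectors $V_m-\eta\partial V_m$, together with the blocks $\eta(X)$ for $X\in\mA$. If all blocks of $\Psi\in\mS$ are good, then
$$\partial\Psi=\sum_V\Psi(V)\rho(V)+\partial\eta\partial\Psi$$
lies in $\partial\Z^{\mathcal H}$ modulo $\Delta$. Given Lemma \ref{lem:nikodym}(2), the expected number of blocks of $V_m-\eta\partial V_m$ through a fixed $(t-1)$-space is $O^*(q^{n-tn})$. By \eqref{eq:chernoff} and Lemma \ref{lem:nikodym}(3), the set $\mathcal H$ is therefore $O^*(q^{-s/2})$-bounded with probability at least $1-3\exp(-q^{n/3})$.

Repeat the experiment $2qkn$ times. With positive probability, all the sets $\mathcal H$ satisfy this bound, and for each $\Psi\in\mS$ there is a repetition in which all its blocks are good. We obtain $f\equiv\partial\Phi_1\pmod\Delta$, where $\Phi_1$ has entries in $\{0,\dots,\Delta-1\}$ and is $O^*(nq^{-s/2})$-bounded.

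The integer vector $(f-\partial\Phi_1)/\Delta$ is also $O^*(nq^{-s/2})$-bounded. Extend each of its signed $t$-spaces to a uniformly random $(k+t)$-space, and add the corresponding signed vector from Lemma \ref{lem:decode} to $\Phi_1$. The result $\Phi$ has boundary $f$. By Lemma \ref{lem:extend}, it can be taken to be $O^*(nq^{-s/2})$-bounded, and hence $q^{-s/4}$-bounded.
\end{proof}

\section{Existence of $q$-Steiner systems}\label{sec:existence}

Under \eqref{eq:div}, we can now write $\one$ as the boundary of $P_1+\dots+P_z$ plus a sparse signed family. In this section we remove the negative blocks, working through the charts from $z$ down to $1$. We call $\eps$ \textbf{small} if $\eps_0\leq\eps\leq q^{-\kappa^c}$ for a sufficiently large absolute constant $c$.

\subsection{Placing trades}
We first show that many trades can be placed without interfering with each other. In this subsection, supports, cells and genericity refer to a fixed chart $j$.

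\begin{definition}
A \textbf{task} consists of a generic subspace $Z^0\leq E$ with $\dim Z^0\leq2k$, an integer $g\leq2k$, and a set of \textbf{marked} subspaces $W\leq Z^0\oplus\Fq^g$, each with $\dim(W\cap Z^0)\leq t$. We call $W\cap Z^0$ the \textbf{root} of $W$.

A \textbf{placement} maps the standard basis of $\Fq^g$ to $g$ \textbf{new vectors} of $E$ that are generic over $Z^0$. It identifies $Z^0\oplus\Fq^g$ with a generic subspace $Z\leq E$. It \textbf{reserves} a cell if, for some marked $W$, the support of the cell lies in $\supp W$ but not in $\supp(W\cap Z^0)$.
\end{definition}

\begin{lemma}\label{lem:place}
Let $\eps$ be small, and let $\mW\subseteq\mG_t$ be $\eps$-thin in chart $j$. Consider a sequence of tasks with the following properties.
\begin{enumerate}
\item Each $a$-space with $a<t$ occurs as a root at most $\eps q^{(t-a)n}$ times.
\item The $t$-spaces that occur as roots do so only once, and they form a set that is $\eps$-thin in chart $j$.
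\end{enumerate}
Then the tasks can be placed in order so that no cell is reserved by two tasks, no reserved cell meets $\mW$, and the union of the reserved cells is $O^*(\eps)$-thin in every chart. On each placement we may impose a further condition, depending on the earlier placements, that uniform new vectors violate with probability at most $1/4$.
\end{lemma}
\begin{proof}
Suppose first that the new vectors are uniform and independent. For a marked $W$, choose a basis $w_1,\dots,w_m$ whose first $a$ members span the root. The other members are then uniform and independent in $E$.

A \emph{pattern} consists of $t$ tails and a $tD\times mD$ matrix of rank $tD$ whose last $(m-a)D$ columns have some rank $s\geq1$. Applying the matrix to the coordinates of $w_1,\dots,w_m$ and attaching the tails gives a random tuple in $E^t$. There are $O^*(1)$ patterns. Every basis of a member of a cell reserved because of $W$ arises from one of them.

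Fix a pattern. If we condition on all the random coordinates except one whose column is non-zero, the tuple is uniform on a $j$-line. Hence
\begin{equation}\label{eq:avoid}
\text{a task reserves a member of a given $\eps'$-thin set with probability $O^*(\eps')$,}
\end{equation}
where thinness refers to chart $j$.

Next, the pattern produces a given tuple with probability at most $q^{-sr}$. It can do so only if the coordinates of $w_1,\dots,w_a$ satisfy a certain system of $tD-s$ independent linear equations with values in $R$. This system has $q^{an-(tD-s)r}$ solutions in $E^a$. When $a=t$, the solutions form a disjoint union of $j$-lines, since $s\geq1$. By (1) and (2), at most $\eps q^{tn-(tD-s)r}$ marked subspaces, over all tasks, satisfy the system. As $q^{tn-tDr}=O^*(1)$, there is a bound $\delta=O^*(\eps)$, with $\delta\geq\eps$, on the expected number of tasks that reserve any given $t$-space.

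Now place the tasks in order, choosing uniformly among the placements that satisfy all the requirements concerning $\mW$, earlier reservations and the further condition. Stop if the union of the reserved cells fails to be $6\delta$-thin in some chart. Before we stop, at least half of all choices of new vectors are allowed, by (G1) and \eqref{eq:avoid}. So all probabilities increase by a factor of at most $2$.

On a fixed line of any chart, each task reserves $O^*(1)$ tuples, and the conditional expectations of these numbers sum to at most $2\delta q^r$. Since $\delta q^r\geq q^{3r/4}$ and there are at most $zq^{tn+tD}$ lines, \eqref{eq:chernoff} shows that with positive probability we never stop.
\end{proof}

\subsection{Absorption}

\begin{definition}
A \textbf{$(j,\eps)$-state} is a triple $(Q,\Phi,\mU)$, where $Q$ is a packing, $\Phi\in\Z^{\mG_k}$ and $\mU\subseteq\mG_t$, such that the following hold.
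\begin{enumerate}
\item[(S1)] $\partial(Q+P_1+\dots+P_j+\Phi)=\one$.
\item[(S2)] $\sh(Q)\subseteq\mU\cup\bigcup_{i>j}\sh(P_i)$.
\item[(S3)] $\Phi$ is $\eps$-bounded, and $\mU$ is $\eps$-thin in every chart.
\item[(S4)] Every $t$-subspace of a block of $\Phi$ has index at most $j$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:round}
Let $1\leq j\leq z$ and let $\eps$ be small. If there is a $(j,\eps)$-state, then there is a $(j-1,O^*(\eps))$-state.
\end{proposition}
\begin{proof}
Let $(Q,\Phi,\mU)$ be a $(j,\eps)$-state. Supports and cells refer to chart $j$. Call a block \emph{low} if all its $t$-subspaces have index less than $j$. We collect low blocks in a signed list $\Phi_{\rm low}$, which is initially empty.

To \emph{split} a block $V$ with sign $\sigma$, we embed $\Fq^{2k}$ in $E$ so that the block $A$ of Lemma \ref{lem:trades}(1) goes to $V$, and we add $\sigma(\Omega^+-\Omega^-)$. This requires $k$ new vectors, cancels $V$ and preserves the boundary. Each $t$-space $X\leq V$ then lies in exactly one new block, which has sign $\sigma$ and which we denote by $V_X$. All other new blocks meet $V$ in dimension less than $t$.

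\smallskip\noindent
\textbf{Step 1: removing overlaps.}
Let $\mW$ be the union of the cells that meet $\sh(Q)$. By (S2) and \eqref{eq:overlap}, the $j$-generic members of $\sh(Q)$ lie in $\mU\cup\bigcup_{i>j}\mB_{j,i}$. By Lemma \ref{lem:thin}, $\mW$ is $O^*(\eps)$-thin in chart $j$.

Let $P'$ be the set of blocks of $P_j$ whose $t$-subspaces lie outside $\mW$. Add the other blocks of $P_j$ to $\Phi$. They form a packing with shadow inside $\mW$, so $\Phi$ is still $O^*(\eps)$-bounded, and (S4) still holds. Now $Q\cup P'$ is a packing. By (S1), every $X$ of index $j$ satisfies
\begin{equation}\label{eq:demand}
\partial\Phi(X)\in\{0,1\},\qquad\text{and}\qquad\partial\Phi(X)=1\ \Longrightarrow\ X\in\mW\setminus\sh(Q).
\end{equation}

\smallskip\noindent
\textbf{Step 2: making the blocks generic.}
Split every block $V$ of $\Phi$ independently, with new vectors that are uniform subject to being generic over $V$ in every chart. By Lemma \ref{lem:extend}, we may assume that the result is $O^*(\eps)$-bounded. By (S4) and (G2), each new block is $i$-generic for some $i\leq j$. Move the low blocks to $\Phi_{\rm low}$. The remaining list $\Phi_1$ consists of $j$-generic blocks, and it satisfies \eqref{eq:demand}.

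\smallskip\noindent
\textbf{Step 3: separating the blocks.}
For each $X$ of index $j$, pair the positive blocks of $\Phi_1$ through $X$ with the negative ones. One positive block is left over if $\partial\Phi_1(X)=1$; we then call $X$ \emph{exceptional}. No block is left over otherwise.

Split every block $V$ of $\Phi_1$ by means of Lemma \ref{lem:place}, avoiding $\mW$. The task of $V$ has $Z^0=V$, and all subspaces meeting $V$ in dimension less than $t$ are marked. The hypotheses hold, with $O^*(\eps)$ in place of $\eps$, because $\Phi_1$ is $O^*(\eps)$-bounded. Here and in Step 4, a \emph{fresh} $t$-space of a task is a $t$-subspace of one of its new blocks that is not contained in $Z^0$. We impose three further conditions.
\begin{itemize}
\item The new vectors are generic over $V$ in every chart.
\item No fresh $t$-space belongs to $\mB$.
\item If $V$ is paired at $X$ with a block $V'$ that was split earlier, then the new vectors are $j$-generic over $V+V'_X$.
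\end{itemize}
Uniform new vectors violate these with probability $O^*(\eps_0)$. For the first and third, this follows from (G1), as $V$ is in at most $\nu$ pairs. For the second, it holds because $\mB$ is $O^*(\eps_0)$-bounded and a fresh $t$-space has a basis whose last vector is uniform given the others.

If $X\leq V$ has index less than $j$, then $V_X$ is low by (G2). Move these blocks to $\Phi_{\rm low}$.

\smallskip\noindent
\textbf{Step 4: cancelling the pairs.}
Let a positive $V$ and a negative $V'$ be paired at $X$. By the third condition, $V_X\cap V'_X=X$ and $Z^0=V_X+V'_X$ is $j$-generic. Embed $\Fq^{3k}$ so that $A_1\mapsto V_X$ and $A_2\mapsto V'_X$, and add $\Theta^+-\Theta^-$. This cancels $V_X$ and $V'_X$. No new block contains $X$. Each other $t$-subspace of $V_X$ or $V'_X$ lies in exactly one new block, which has the same sign as the block it replaces.

We place these trades by Lemma \ref{lem:place}, with the new blocks marked, avoiding $\mW$ and the cells reserved in Step 3. To check the hypotheses, note that in both steps the cell of a fresh $t$-space is reserved by its task. Also, each $(t-1)$-subspace of a new block lies in a fresh $t$-subspace of that block, and a fresh $t$-space lies in two new blocks of its task. So the new blocks of Step 3 form an $O^*(\eps)$-bounded list. By Lemma \ref{lem:trades}(2), the roots in Step 4 are subspaces of these blocks, which gives hypothesis (1). The $t$-dimensional roots are distinct fresh $t$-spaces of Step 3, which gives hypothesis (2). The same argument shows that the new blocks of Step 4 form an $O^*(\eps)$-bounded list.

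Let $\Phi^+$ and $\Phi^-$ be the positive and negative blocks that remain outside $\Phi_{\rm low}$. They are $j$-generic. Each of their $t$-subspaces is either exceptional, or fresh for exactly one task. It cannot be both, since exceptional $t$-spaces lie in $\mW$. An exceptional $t$-space lies in one block of $\Phi^+$ and in none of $\Phi^-$. A fresh $t$-space is created in one block of each sign, and this is changed only by the transfer to $\Phi_{\rm low}$ in Step 3. We conclude the following.
\begin{enumerate}
\item[(a)] $\Phi^+$ and $\Phi^-$ are packings. A member of $\sh(\Phi^+)\setminus\sh(\Phi^-)$ is either exceptional, or has index less than $j$ and does not belong to $\mB$.
\end{enumerate}

Now let $W\in\Phi^-$, and consider a cell with support $S\leq\supp W$. We claim that the cell is reserved by a task whose space $Z$ satisfies $S\leq\supp(W\cap Z)$. If $W$ comes from Step 3, then it is not of the form $V_X$, so it is marked and its own task reserves the cell. If $W$ comes from Step 4, then its own task reserves the cell, unless $S$ is the support of the root of $W$. In that case the root is a fresh $t$-space of a task of Step 3, and we use that task. This proves the claim. Each cell is reserved at most once, so (G3) and (a) give the following.
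\begin{enumerate}
\item[(b)] No cell has its support inside the supports of two different blocks of $\Phi^-$.
\item[(c)] If $W\in\Phi^-$, $X\in\sh(\Phi^+)$ and $\supp X\leq\supp W$, then $X\leq W$.
\end{enumerate}
Indeed, in (b) the two blocks would share a $t$-subspace of $Z$. In (c), the cell of $X$ is reserved, so $X$ is not exceptional. It is thus fresh for the reserving task, and $X\leq Z$.

\smallskip\noindent
\textbf{Step 5: absorbing the negative blocks.}
For $W\in\Phi^-$, let $\mD(W)$ be as in Lemma \ref{lem:flip}, and let $T(W)\subseteq T_j$ have the same shadow. These shadows consist of reserved cells, and they are pairwise disjoint by (b). Put
$$Q'=\Phi^+\cup\bigcup_{W\in\Phi^-}(\mD(W)\setminus\{W\}),\qquad T'=\bigcup_{W\in\Phi^-}T(W).$$
By (a), (b) and (c), $Q'$ is a packing, and $\partial(\Phi^+-\Phi^-)=\partial(Q'-T')$. As reserved cells avoid $\mW$, we have $T'\cap P_j\subseteq P'$. Define
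$$Q^*=Q+Q'+(P'\setminus T'),\qquad\Phi^*=\Phi_{\rm low}-(T'\setminus P_j),$$
and let $\mU^*$ be the union of $\mU$ and all reserved cells.

We check that $Q^*$ is a packing. The shadow of $Q$ is disjoint from that of $P'$. It is also disjoint from that of $Q'$, whose members are reserved or exceptional. Suppose that $X$ lies in the shadows of both $Q'$ and $P'\setminus T'$. Then $X\notin\mW$, so $X$ is not exceptional. Since $T_j$ is a packing, $X\notin\sh(T')$, and so $X\in\sh(\Phi^+)\setminus\sh(\Phi^-)$. By (a), $X$ has index less than $j$ and is not in $\mB$. This contradicts \eqref{eq:overlap}, because $X\in\sh(P_j)$.

Finally, we verify (S1)--(S4) for $j-1$. Property (S1) follows from $P'-T'=(P'\setminus T')-(T'\setminus P_j)$. Property (S2) holds because exceptional $t$-spaces lie in $\sh(P_j)$. Property (S3) holds because $\Phi_{\rm low}$ is $O^*(\eps)$-bounded, the reserved cells are $O^*(\eps)$-thin in every chart, and $T'$ is a packing with reserved shadow. Property (S4) holds because every block of $T_j\setminus P_j$ is low.
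\end{proof}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $q$ be a prime power, let $1\leq t<k$, and let $n\geq(qk)^C$. A $q$-Steiner system $S_q(t,k,n)$ exists if and only if \eqref{eq:div} holds.
\end{theorem}
\begin{proof}
Only sufficiency needs proof. By Theorem \ref{thm:RS} and Corollary \ref{cor:error}, Proposition \ref{prop:integral} applies to $\one-\partial(P_1+\dots+P_z)$. It gives a $(z,\eps)$-state $(\emptyset,\Phi,\emptyset)$ with $\eps=q^{-n/\kappa^c}\geq\eps_0$.

Each application of Proposition \ref{prop:round} multiplies $\eps$ by the same factor $O^*(1)$. Since $z$ is polynomial, $z$ applications multiply it by $O^*(1)$ in total. If $C$ is large enough, the parameter therefore stays small throughout, and we reach a state $(Q,\Phi,\mU)$ with $j=0$. Then $\Phi=0$ by (S4), and $\partial Q=\one$ by (S1).
\end{proof}

\subsection{Consequences}

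We first restate the theorem in terms of $q$-matroids.

\begin{corollary}\label{cor:pmd}
Let $n\geq(qk)^C$. There is a paving $q$-perfect matroid design of rank $t+1$ on $\Fq^n$ with hyperplanes of dimension $k$ if and only if \eqref{eq:div} holds. Every such $q$-matroid is irreducible with respect to the free product.
\end{corollary}
\begin{proof}
In a paving $q$-matroid of rank $t+1$, every $t$-space lies in a unique hyperplane, namely its closure. Conversely, the blocks of a Steiner system, together with $\Fq^n$ and the subspaces of dimension less than $t$, are the flats of a $q$-matroid \cite{BCIJS}. The first claim thus follows from Theorem \ref{thm:main}.

By \cite{ABF}, a reducible $q$-matroid has a proper non-zero subspace that is comparable with every cyclic flat. Each block is a cyclic flat, since the restriction to it is uniform of rank $t<k$. The blocks form an antichain with sum $\Fq^n$ and intersection $0$, so no such subspace exists.
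\end{proof}

Let $A_q(n,2\delta;k)$ be the largest size of a set of $k$-spaces of $\Fq^n$ with pairwise subspace distance at least $2\delta$. For $\delta=k-t+1$ these sets are the packings, so we obtain exact values.

\begin{corollary}
If $n\geq(qk)^C$ and \eqref{eq:div} holds, then $A_q(n,2(k-t+1);k)=\qb{n}{t}\big/\qb{k}{t}$.
\end{corollary}

For $t=k-1$, the divisibility conditions are met by many $n$ of polynomial size.

\begin{corollary}
If $n\geq(qk)^C$ and $n-k+1$ has no prime factor less than or equal to $k$, then an $S_q(k-1,k,n)$ exists. In particular, one exists for some $n$ with $k<n\leq3(qk)^C$.
\end{corollary}
\begin{proof}
Put $m=n-k$ and $[j]=(q^j-1)/(q-1)$. The conditions \eqref{eq:div} say that $[j]$ divides $\qb{m+j}{j-1}$ for $2\leq j\leq k$. This follows from $[j]\qb{m+j}{j}=[m+1]\qb{m+j}{j-1}$ and $\gcd([j],[m+1])=[\gcd(j,m+1)]=1$. The last claim follows from Bertrand's postulate.
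\end{proof}

\section{Open Problems}\label{sec:open}
We close with some questions left open by Theorem \ref{thm:main}.

\begin{enumerate}
\item Is there a threshold for $n$ that depends on $k$ but not on $q$? In our proof, $q$ contributes to the dimension only through the rank tests in Lemma \ref{lem:completion} and the number of complements in Lemma \ref{lem:relations}.
\item For fixed $q$, are the conditions \eqref{eq:div} sufficient as soon as $n$ exceeds a constant multiple of $k$? A first step would be to find the least $D$ for which Theorem \ref{thm:cell} holds.
\item Can the set of all $k$-spaces of $\Fq^n$ be partitioned into Steiner systems whenever $n$ is polynomially large and \eqref{eq:div} holds?
\item The $q$-matroids in Corollary \ref{cor:pmd} have non-trivial cyclic flats of only one rank. Which sequences of flat dimensions occur for $q$-perfect matroid designs that are not paving?
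\end{enumerate}

\end{document}
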